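# Square-integrable curvature and minimality of the clasp in the Gehring link problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the balance criterion of Cantarella, Fu, Kusner, Sullivan and Wrinkle by showing that the squared curvature of a critical link is dominated by its contact pressure. Critical links are therefore $W^{2,2}$ and $C^{1,1/2}$, which proves their conjecture that the curvature is absolutely continuous. For links with fixed endpoints both exponents are optimal, so the suggested regularity $C^{1,2/3}$ fails. We also prove that their critical clasps are global length minimizers, unique up to the obvious motions, with no assumption of planarity or symmetry. The same proof solves the clasp problem for ordinary ropelength.

## 1. Introduction

### 1.1 Known results

A *link* $L$ is a finite family of pairwise disjoint rectifiable curves in $\mathbb R^3$, each of which may intersect itself. Its *link-thickness* is the least distance between different components, which we normalize to $1$. The Gehring problem asks to minimize length while keeping link-thickness at least $1$. A *strut* is a pair $\{x,y\}$ of points on different components with $|x-y|=1$. We write $s$ for arclength and $T$ for the unit tangent.

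The main theorem of Cantarella, Fu, Kusner, Sullivan and Wrinkle is the following.

**Balance criterion** ([1, Theorem 6.1 and Proposition 6.6]). *A closed link is critical if and only if there is a finite positive measure $\mu$ on its struts such that*
$$\int_L\langle T,\zeta'\rangle\,ds=\int\langle \zeta_y-\zeta_x,\;y-x\rangle\,d\mu \tag{1}$$
*for every smooth vector field $\zeta$ along $L$. Local minimizers are critical.*

They also treat *generalized links*, which may have obstacles and arcs with constrained endpoints. For these, "critical" will mean strongly critical in the sense of [1]. Let $L^\circ$ be the set of points of $L$ that are neither endpoints nor in contact with an obstacle. By [1, Theorem 8.4], criticality implies (1) for fields supported in $L^\circ$. For fixed endpoints and no obstacles, criticality is equivalent to (1) for all smooth fields vanishing at the endpoints.

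To my knowledge, the best previous results on regularity and on the clasp are as follows.

*Regularity.* Critical links are $C^1$ and have finite total curvature [1, §6]. It is conjectured there that the curvature measure is absolutely continuous. The simple clasp, a generalized link, is exactly $C^{1,2/3}$. The authors ask for the optimal regularity, and whether every critical curve is $C^{1,2/3}$ [1, §§9, 11].

*The clasp.* Candidate tight clasps were found by Starostin [4] and in [1]. They were proved critical for the Gehring problem in [1], and versions with a curvature bound were proved critical in [2]; see also [5]. Minimality was asserted only under symmetry assumptions, and the unrestricted question is posed in [1, §11]. The links previously proved to be global minimizers are those attaining the bounds of [3], which consist of circular arcs and segments; see the recent account in [6].

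### 1.2 New results

Given $\mu$ as in (1), define the *pressure* $m$, a finite measure on $L$, by
$$\int\chi\,dm=\int\big(\chi(x)+\chi(y)\big)\,d\mu .$$

**Theorem A.** *Let $L$ be a critical closed or generalized link. Then $L^\circ$ is of class $W^{2,2}$ in arclength. For every balancing measure, the curvature $\kappa=|T'|$ satisfies*
$$\kappa^2\,ds\le m\quad\text{as measures on }L^\circ .$$
*In particular, on $L^\circ$ the curvature measure is absolutely continuous and the curve is $C^{1,1/2}$. If $L$ is closed, then*
$$\int_L\kappa^2\,ds\le 2\operatorname{Len}(L).$$

**Theorem B.** *For every $k\ge2$ there is a critical link of $4k+1$ embedded arcs, with fixed endpoints and no obstacles, having an interior point $s=0$ at which*
$$|T(s)-T(0)|\sim C\,s^{1/2+2^{-k}}\qquad(s\downarrow0),\quad C>0.$$
*Hence Theorem A is false with $C^{1,\alpha}$ for any $\alpha>1/2$, and with $W^{2,p}$ for any $p>2$. For $k=3$ the link is not $C^{1,2/3}$.*

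To state the third theorem, fix $0<\tau\le1$ and $R\ge1$, and put $\sigma=\sqrt{1-\tau^2}$. Following [1, §9], consider disjoint rectifiable arcs $A,B$ such that:

- $A$ runs from the plane $\tau z-\sigma x=R$ to the plane $\tau z+\sigma x=R$;
- $B$ runs from the plane $-\tau z-\sigma y=R$ to the plane $-\tau z+\sigma y=R$;
- $B\subset W_A:=\{\tau z+\sigma|x|\le R\}$ and $A\subset W_B:=\{-\tau z+\sigma|y|\le R\}$.

We call $(A,B)$ a *$\tau$-clasp* if the signed number of crossings of $B$ over $A$, defined as a degree in §4.1, is nonzero. This includes the whole link-homotopy class considered in [1]. The *simple clasp* is the case $\tau=1$.

For $0\le r\le1$, call a clasp *$r$-admissible* if $\operatorname{dist}(A,B)\ge1$ and, when $r>0$, both arcs are $C^{1,1}$ with curvature at most $1/r$. For $u,v\in[0,1)$ write
$$X=\frac1{\sqrt{1-u^2}},\quad Y=\frac1{\sqrt{1-v^2}},\quad p=uX,\quad q=vY,$$
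$$c=c(u,v)=\sqrt{1+p^2+q^2}=\sqrt{X^2+Y^2-1}.$$
For $0<u<\tau$ and $v=\tau-u$, put
$$M(u)=\max\{\,c,\;\;Y+r(X-1),\;\;X+r(Y-1)\,\}.$$

**Theorem C.** *Every $r$-admissible $\tau$-clasp satisfies*
$$\operatorname{Len}(A)+\operatorname{Len}(B)\ \ge\ 4R+2\int_0^\tau M(u)\,du. \tag{2}$$
*Equality holds for an explicit clasp $C_{\tau,r}$, made of congruent convex arcs in perpendicular planes. It is the only minimizer, up to translation (adjusting the lengths of its straight ends) and, if $\tau=1$, rotation about a vertical axis. Moreover:*

1. *$C_{\tau,0}$ is the critical clasp of [1, Theorem 9.5], which therefore solves the Gehring clasp problem.*
2. *$C_{\tau,1/2}$ solves the clasp problem for ordinary ropelength, where the constraint is $\operatorname{reach}(A\cup B)\ge1/2$.*

For the simple Gehring clasp, the least excess of length over $4R$ is thus
$$2\int_0^1\sqrt{\frac{1-u^2(1-u)^2}{(1-u^2)\,(1-(1-u)^2)}}\;du\approx4.262897 .$$
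The clasp shapes go back to [1, 2, 4]. What is new is the lower bound and the uniqueness.

The examples of Theorem B have endpoints, as the clasp does. I do not determine whether closed critical links, or minimizers, have a better Hölder exponent than $1/2$. Minimality of the Borromean configuration of [1] is not addressed.

The classical tools used below are Nirenberg's difference quotients, Cauchy's support-function formula, Minkowski symmetrization, and the monotone matching argument of one-dimensional optimal transport. Degree theory is used for a different question about thick links in [6]. Notation in §§2 and 3 is local to those sections.

## 2. Proof of Theorem A

By mollification, (1) holds for Lipschitz fields compactly supported in $L^\circ$.

Let $\gamma$ be the arclength parametrization of a component. Let $\chi\ge0$ be a smooth function on that component with compact support in $L^\circ$. For small $h>0$ write $Df(s)=(f(s+h)-f(s))/h$. Set $\eta=\chi\,D\gamma$ and
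$$\zeta(s)=\frac{\eta(s)-\eta(s-h)}h
=\chi(s)\frac{\gamma(s+h)-\gamma(s)}{h^2}+\chi(s-h)\frac{\gamma(s-h)-\gamma(s)}{h^2}.$$
Put $\zeta=0$ on the other components.

Suppose $\{\gamma(s),y\}$ is a strut. Expanding $|\gamma(s\pm h)-y|^2\ge1=|\gamma(s)-y|^2$ gives
$$\langle\gamma(s\pm h)-\gamma(s),\,y-\gamma(s)\rangle\le\tfrac12|\gamma(s\pm h)-\gamma(s)|^2\le\tfrac12h^2 .$$
Therefore (1) yields
$$-\int\langle T,\zeta'\rangle\,ds\le\int\frac{\chi(s)+\chi(s-h)}2\,dm(s).$$
On the other hand, since $(D\gamma)'=DT$,
$$-\int\langle T,\zeta'\rangle\,ds=\int\langle DT,\eta'\rangle\,ds
=\int\chi|DT|^2\,ds-\frac12\int\chi''\,|D\gamma|^2\,ds .$$
We have $|D\gamma|\le1$, and $|D\gamma|\to1$ almost everywhere as $h\to0$. So the last integral tends to $\int\chi''\,ds=0$, and
$$\limsup_{h\to0}\int\chi|DT|^2\,ds\le\int\chi\,dm .$$

The difference quotients of $T$ are thus locally bounded in $L^2$, so $T\in W^{1,2}_{\rm loc}$. Weak lower semicontinuity gives $\int\chi\kappa^2ds\le\int\chi\,dm$ for all such $\chi$. This proves $\kappa^2ds\le m$. As $m$ is finite, $\kappa\in L^2(L^\circ)$, and Cauchy–Schwarz gives
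$$|T(s)-T(s')|^2\le m(L)\,|s-s'|$$
on each arc of $L^\circ$.

If $L$ is closed, take $\zeta_x=x$ in (1). This shows that $\mu$ has total mass $\operatorname{Len}(L)$, so $m(L)=2\operatorname{Len}(L)$. ∎

## 3. Proof of Theorem B

We squeeze a central arc between two mirror-image chains of arcs. Each arc in a chain concentrates the force it carries onto a quadratically shorter piece of the next arc inward.

### Step 1. The initial configuration

Choose an orthonormal basis $N_0,E_0,E_1$, and define for $i\ge1$
$$N_i=\tfrac12N_{i-1}-\tfrac{\sqrt3}2E_{i-1},\qquad E_{i+1}=-\tfrac{\sqrt3}2N_{i-1}-\tfrac12E_{i-1}.$$
Each triple $(N_i,E_i,E_{i+1})$ is orthonormal.

Consider the tree consisting of the path $-k,\dots,k$, with a leaf $i'$ attached to each $i\neq0$. It has $4k+1$ vertices. We assign a point $P_v$ and a unit vector $T_v$ to each vertex. Put $P_0=0$ and $T_0=E_0$, and for $1\le i\le k$ put
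$$P_i=P_{i-1}+N_{i-1},\quad T_i=E_i,\qquad P_{i'}=P_i+E_{i-1},\quad T_{i'}=-N_{i-1}.$$
For negative indices, take the mirror images in the plane $\Pi=N_0^\perp$.

For adjacent $v,w$ write $n_{vw}=P_w-P_v$ and $c_{vw}=\langle T_v,T_w\rangle$. Then $(n_{vw},T_v,T_w)$ is orthonormal.

*Nonadjacent vertices are more than $1$ apart.* To see this, note that the unit vector $e=(\sqrt3N_i-E_i-E_{i+1})/\sqrt5$ is independent of $i$. On the nonnegative half of the tree there are three cases.

- If the indices differ by at least $2$, the $e$-coordinates differ by at least $(2\sqrt3-1)/\sqrt5>1$.
- Two vertices with a common neighbour are at least $\sqrt2$ apart, since edges meet at $90^\circ$, $120^\circ$ or $150^\circ$.
- For consecutive leaves, $\langle P_{(i+1)'}-P_{i'},N_i\rangle=1+\sqrt3/2$.

For vertices in opposite halves, note that $\langle N_i,e\rangle=\sqrt{3/5}$ implies $\langle N_i,N_0\rangle\ge1/5$. So the $N_0$-coordinate of $P_i$ is at least $1$ for $i\ge1$, and at least $17/10$ for $i\geq3$. Those of $P_{1'}$ and $P_{2'}$ are $1$ and $3/2$. Thus every vertex of positive index has $N_0$-coordinate greater than $1/2$, which settles this case.

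### Step 2. An analytic evolution

Let the points and vectors evolve by
$$\dot P_v=\lambda_vT_v,\qquad \dot T_v=\sum_{w\sim v}\mu_{vw}\,n_{vw}. \tag{3}$$
The $8k+1$ scalars $\lambda_v$ and $\mu_{vw}=\mu_{wv}$ are to be determined by the $8k+1$ linear equations
$$\langle\dot T_v,n_{vw}\rangle=\lambda_v|T_v|^2-c_{vw}\lambda_w\quad(\text{ordered pairs }v\sim w),\qquad \mu_{01}+\mu_{0,-1}=2, \tag{4}$$
in which $\dot T_v$ stands for the sum in (3).

Initially all $c_{vw}$ vanish, and the equations at each vertex are equivalent to the following.

- At $0$: $\lambda_0=0$ and $\mu_{01}=\mu_{0,-1}$.
- At $1\le i<k$: $\lambda_i=0$, and $(\mu_{i,i-1},\mu_{ii'},\mu_{i,i+1})$ is a multiple of $(1,\sqrt3,2)$. This follows from the relation $n_{i,i-1}+\sqrt3\,n_{ii'}+2n_{i,i+1}=0$.
- At $k$: $\lambda_k=\mu_{k,k-1}=\mu_{kk'}$.
- At a leaf: $\lambda_{i'}=\mu_{ii'}$.

The negative half is the same. So the square system (4) initially has a unique solution. In it, all $\mu_{vw}$, all $\lambda_{i'}$ and $\lambda_k$ are positive.

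The system remains invertible nearby. Hence (3) is an analytic ordinary differential equation, with an analytic solution for small $t$. By uniqueness the solution is mirror symmetric. In particular $P_0,T_0\in\Pi$ and $\mu_{01}\equiv1$.

The first equations in (4) say that $\frac{d}{dt}\langle T_v,n_{vw}\rangle=0$. Hence $T_v\perp n_{vw}$ for all $t$, and then (3) gives $|T_v|\equiv|n_{vw}|\equiv1$.

### Step 3. Orders of vanishing

All estimates are for $t\downarrow0$. We use the fact that $\int_0^t|\varphi|=O(t|\varphi(t)|)$ for analytic $\varphi$. Put $s_i(t)=\int_0^t\lambda_i$ and $K_i=E_{i-1}-N_{i-1}$. We claim that for $1\le i\le k$,
$$\lambda_{i-1}=O(t|\lambda_i|),\qquad \dot T_i=\lambda_i\big(K_i+O(t)\big). \tag{5}$$

Let $\pi$ be orthogonal projection onto $\Pi$, and let $\nu=\pi n_{01}$. Then $\nu(0)=0$ and
$$\dot T_0=2\nu,\qquad\dot\nu=\lambda_1\pi T_1-\lambda_0T_0,\qquad\lambda_0=2|\nu|^2+c_{01}\lambda_1. \tag{6}$$
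It follows that $\lambda_0=O(t|\lambda_0|+t|\lambda_1|)$. This proves the first estimate in (5) for $i=1$.

Suppose the first estimate holds for some $i$. The vector $\dot T_{i'}$ is parallel to $n_{ii'}$ and so perpendicular to $T_i$. Thus $\dot c_{ii'}=\langle\dot T_i,T_{i'}\rangle$, and $c_{ii'}=O(t|\dot T_i|)$. By (4) and $|T_i|\equiv1$,
$$\langle\dot T_i,n_{i,i-1}\rangle=\lambda_i+O(t|\lambda_i|),\qquad
\langle\dot T_i,n_{ii'}\rangle=\lambda_i+O(t|\dot T_i|),\qquad\langle\dot T_i,T_i\rangle=0 .$$
The vectors $n_{i,i-1},n_{ii'},T_i$ are within $O(t)$ of the orthonormal basis $-N_{i-1},E_{i-1},E_i$. The second estimate in (5) follows.

If $i<k$, equation (4) for the pair $(i,i+1)$ now reads
$$c_{i,i+1}\lambda_{i+1}=\lambda_i\big(1-\langle K_i,N_i\rangle+O(t)\big)=\lambda_i\Big(\tfrac{3+\sqrt3}2+O(t)\Big). \tag{7}$$
Since $c_{i,i+1}=O(t)$, this gives the first estimate for $i+1$. So (5) holds by induction.

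From (5) and (6),
$$\dot T_0=2\nu=2s_1\big(E_1+O(t)\big). \tag{8}$$
Thus $\dot T_i=O(t|\lambda_{i+1}|)$ for all $0\le i<k$. As $\langle E_i,K_{i+1}\rangle=1$, we get $\dot c_{i,i+1}=\lambda_{i+1}(1+O(t))$, and so $c_{i,i+1}=s_{i+1}(1+O(t))$.

Substitute this in (7). For $i=0$, substitute it instead in (6), where $|\nu|^2=O(t|s_1\lambda_1|)$. The result is
$$\lambda_i=s_{i+1}\lambda_{i+1}\big(C_i+O(t)\big),\qquad C_i>0,\quad 0\le i<k .$$
Since $\lambda_k(0)>0$, downward induction shows that every $\lambda_i$ is positive for small $t>0$, and that $s_i$ is asymptotic to a positive multiple of $t^{2^{k-i}}$. By (8),
$$|T_0(t)-T_0(0)|\sim C't^{2^{k-1}+1}\sim C\,s_0(t)^{1/2+2^{-k}}. \tag{9}$$

### Step 4. Thickness and balance

Fix a small $\varepsilon>0$. Extend each arc $P_v([0,\varepsilon])$ at both ends by a short tangent segment. The extended arcs are $C^1$ in arclength. They are embedded, because their tangents are nearly constant. By Step 1, nonadjacent arcs are more than $1$ apart.

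For adjacent $v,w$ we claim that
$$\langle T_v(a),T_w(b)\rangle\ge0\qquad\text{for all }a,b\in[0,\varepsilon]. \tag{10}$$
This function vanishes at $(0,0)$. For an edge $(i,i+1)$ it is nondecreasing in both variables. This follows from (5), (8) and
$$\langle K_{i+1},E_i\rangle=1,\qquad\langle K_i,E_{i+1}\rangle=\tfrac{\sqrt3-1}2>0 .$$
For an edge $(i,i')$ it is nondecreasing in $a$, because $\langle K_i,-N_{i-1}\rangle=1$. At $a=0$ its $b$-derivative is
$$-\mu_{ii'}\langle T_i(0),n_{ii'}(b)\rangle=\mu_{ii'}\langle T_i(b)-T_i(0),n_{ii'}(b)\rangle,$$
which is nonnegative because $\langle K_i,E_{i-1}\rangle=1$. This proves (10).

Put $d=P_w(b)-P_v(a)$. Since $T_w(b)\perp n_{vw}(b)$,
$$\langle d,T_w(b)\rangle=\int_a^b\lambda_v(t)\,\langle T_v(t),T_w(b)\rangle\,dt .$$
By (10), $(b-a)\langle d,T_w(b)\rangle\ge0$. Symmetrically, $(b-a)\langle d,T_v(a)\rangle\ge0$. For fixed $a$, the distance $|d|$ is therefore least at $b=a$, where it equals $1$.

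Passing to points of the tangent extensions replaces $d$ by $d+yT_w(b)-xT_v(a)$. Here $y>0$ only if $b=\varepsilon$, and $y<0$ only if $b=0$; likewise for $x$ and $a$. The added vector has nonnegative inner product with $d$, so the distance is still at least $1$.

The link thus has link-thickness $1$, and the pairs $\{P_v(t),P_w(t)\}$ with $v\sim w$ are struts. Give them the positive measures $\mu_{vw}(t)\,dt$. Integration by parts and (3) give (1) for all smooth fields vanishing at the endpoints. So the link is critical, and (9) is the asserted asymptotic. The statement about $W^{2,p}$ follows from the embedding $W^{2,p}\subset C^{1,1-1/p}$. ∎

## 4. The lower bound for clasps

### 4.1 A pair of chords with aligned midpoints

We use the Brouwer degree at $0$ of a continuous map from an open subset of $\mathbb R^2$ to $\mathbb R^2$ with compact zero set [7, Chapter 1]. It depends only on the map near its zero set. If it is nonzero, the image contains a neighbourhood of $0$. If a map on a relatively open subset of $\mathbb R^2\times[0,1]$ has compact zero set, then all its slices have the same degree.

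Write $A=(\alpha,z_A)$ and $B=(\beta,z_B)$, where $\alpha,\beta$ are the horizontal projections. On the parameter rectangle $Q$ put
$$F(s,t)=\beta(t)-\alpha(s),\qquad Z(s,t)=z_B(t)-z_A(s).$$
The endpoint and wedge conditions give
$$\tau Z\le\sigma|F|\quad\text{on }\partial Q. \tag{11}$$
Since $A$ and $B$ are disjoint, $\{F=0,\ Z>0\}$ is then a compact subset of $\operatorname{int}Q$. The *signed number of crossings of $B$ over $A$* is the degree of $F$ on $\{Z>0\}\cap\operatorname{int}Q$. It is invariant under link homotopies respecting the constraints, and it equals $\pm1$ for the clasps of [1].

From now on $(A,B)$ is an $r$-admissible $\tau$-clasp. Let $\xi(s)$ and $\eta(t)$ be the arclength functions of $\alpha$ and $\beta$, each starting at $0$.

**Lemma 1.** *Let $a,b\ge0$ with $a^2+b^2<\tau^2$. There are parameters $s_-\le s_+$ and $t_-\le t_+$ with*
$$\xi(s_+)-\xi(s_-)=2a,\qquad\eta(t_+)-\eta(t_-)=2b,$$
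*such that the midpoint of $B(t_\pm)$ lies vertically above the midpoint of $A(s_\pm)$, at a height*
$$d\ge\sqrt{1-|h|^2-|k|^2}\ge\sqrt{1-a^2-b^2}.$$
*Here $h=\frac12(\alpha(s_+)-\alpha(s_-))$ and $k=\frac12(\beta(t_+)-\beta(t_-))$. If $a=0$ we may take $s_-=s_+$, and similarly if $b=0$.*

*Proof.* It suffices to prove the statement with the conditions $s_+-s_-=2a$ and $t_+-t_-=2b$, for any parametrizations in which $\alpha$ and $\beta$ are $1$-Lipschitz. Indeed, we can then use the parameters $\xi(s)+\varepsilon s$ and $\eta(t)+\varepsilon t$, let $\varepsilon\to0$, and pass to a convergent subsequence.

Put $\rho=\sqrt{a^2+b^2}$ and
$$\Omega=\{|F|<\tau,\ Z>0\},\qquad K=\{|F|\le\rho,\ Z>0\}\subset\Omega .$$
Since $|F|^2+Z^2\ge1$, the set $K$ is compact, and $Z>\sigma$ on $\Omega$. By (11), $\Omega$ is an open subset of $\operatorname{int}Q$.

For $\lambda\in[0,1]$, consider the rectangle with corners
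$$c_{ij}=(s+i\lambda a,\;t+j\lambda b),\qquad i,j\in\{\pm1\}.$$
Let $U\subset\mathbb R^2\times[0,1]$ be the relatively open set of $(s,t,\lambda)$ for which all four corners lie in $\operatorname{int}Q$. On $U$ define $\Phi=\frac14\sum F(c_{ij})$, and define $h,k$ using $s_\pm=s\pm\lambda a$ and $t_\pm=t\pm\lambda b$. Thus $\Phi=0$ says that the two horizontal midpoints coincide. At such a point,
$$|F(c_{ij})|^2=|h|^2+|k|^2-2ij\langle h,k\rangle .$$
Call the pair of opposite corners with $ij=\epsilon$ *short* if $\epsilon\langle h,k\rangle\ge0$. At a zero of $\Phi$, both corners of a short pair satisfy
$$|F|^2\le|h|^2+|k|^2\le\rho^2. \tag{12}$$

Let $S$ be the set of zeros of $\Phi$ for which some short pair lies in $K$. It is compact: the defining conditions are closed, and if two opposite corners lie in $K$ then all four lie in $\operatorname{int}Q$.

*Claim: at a point of $S$ with $\langle h,k\rangle=0$, all four corners lie in $K$.*

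Place the horizontal origin at the common midpoint, so that $\alpha(s_\pm)=\pm h$ and $\beta(t_\pm)=\pm k$. Every point $P\in\alpha([s_-,s_+])$ satisfies $|P-h|+|P+h|\le2a$. We show, after possibly exchanging the roles of $\alpha$ and $\beta$, that $|P\pm k|\le\rho$ for all such $P$.

This is clear if $h=k=0$. Otherwise let $n=\sqrt{|h|^2+|k|^2}$. Since $a^2+b^2=\rho^2$, either $h\ne0$ and $an\le\rho|h|$, or $k\neq0$ and $bn\le\rho|k|$. Assume the former. Each of $\pm k$ is at distance $n$ from both $h$ and $-h$. Ptolemy's inequality therefore gives
$$2|h|\,|P\pm k|\le n\big(|P-h|+|P+h|\big)\le2an\le2\rho|h|,$$
as required.

Thus $|F|\le\rho<1$ along two opposite sides of the rectangle, and $Z$ cannot vanish on those sides. Each of them contains a corner in $K$, so both lie entirely in $K$. This proves the claim.

Next, $S$ is relatively open in $\Phi^{-1}(0)$. Near a point of $S$ with $\langle h,k\rangle\neq0$, the short pair is unchanged and stays in $\Omega$. Near a point of $S$ with $\langle h,k\rangle=0$, all four corners stay in $\Omega$, by the claim. In both cases, (12) shows that nearby zeros of $\Phi$ have a short pair in $K$.

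Hence there is a relatively open $U'\subset U$ in which the zero set of $\Phi$ is exactly the compact set $S$. At $\lambda=0$ we have $\Phi=F$, and the slice of $S$ is $\{F=0,\ Z>0\}$. The degree there is nonzero, so $S$ contains a point with $\lambda=1$.

At that point, (12) gives $Z\ge\sqrt{1-|h|^2-|k|^2}$ at two opposite corners. The average of these two values of $Z$ is $d$. ∎

### 4.2 Length and support functions

For $0\le u,v<\tau$ define
$$f_A(u)=\tfrac12\Big[\max_s\,(p\xi-z_A)+\max_s\,(-p\xi-z_A)\Big],$$
$$f_B(v)=\tfrac12\Big[\max_t\,(q\eta+z_B)+\max_t\,(-q\eta+z_B)\Big].$$
These are symmetrized support functions of the unfolded plane curves $(\xi,z_A)$ and $(\eta,-z_B)$.

Parametrize $A$ by arclength $s\in[0,\ell]$. Write $(\xi',z_A')=(\cos\theta,\sin\theta)$ with $|\theta|\le\pi/2$, and let $\phi_0=\arcsin\tau$. Put
$$G_\phi(s)=\xi(s)\sin\phi-z_A(s)\cos\phi,\qquad H(\phi)=\max_sG_\phi(s).$$
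Then $G_\phi'=\sin(\phi-\theta)$, and $H(\phi)+H(-\phi)=2\cos\phi\,f_A(\sin\phi)$ for $0\le\phi<\phi_0$. The next two lemmas apply equally to $B$, with $-z_B$ in place of $z_A$.

**Lemma 2.** *We have*
$$\operatorname{Len}(A)\ge2R+2\int_0^\tau f_A(u)\,du .$$
*Equality holds if and only if both of the following hold:*

- *$\theta$ agrees almost everywhere with a nondecreasing function taking values in $[-\phi_0,\phi_0]$;*
- *if $\tau<1$, then $\xi(\ell)=x(\ell)-x(0)$, where $x$ is the first coordinate of $A$.*

*Proof.* For $|\phi|<\phi_0$, let $s(\phi)$ be the smallest maximizer of $G_\phi$, equivalently of $\xi\tan\phi-z_A$.

The function $s(\phi)$ is nondecreasing. Indeed, if $\phi<\phi'$, adding the two maximality inequalities gives $\xi(s(\phi))\le\xi(s(\phi'))$. If this is strict, then $s(\phi)<s(\phi')$. If it is an equality, both parameters maximize both functions, so they coincide.

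Let $\omega:[0,\ell]\to[-\phi_0,\phi_0]$ be the nondecreasing generalized inverse of $s(\phi)$. By Fubini's theorem,
$$\begin{aligned}2\int_0^\tau f_A\,du=\int_{-\phi_0}^{\phi_0}H\,d\phi
&=-2\tau z_A(0)+\int_0^\ell\!\int_{\omega(s)}^{\phi_0}\sin(\phi-\theta(s))\,d\phi\,ds\\
&=\int_0^\ell\cos(\omega-\theta)\,ds-\Big[\sigma\xi(\ell)+\tau z_A(0)+\tau z_A(\ell)\Big].\end{aligned}$$
The last integral is at most $\ell$. The bracket is at least $2R$, by $\xi(\ell)\ge x(\ell)-x(0)$ and the endpoint conditions. This proves the inequality and the necessity of the equality conditions.

Conversely, suppose $\theta$ is nondecreasing with values in $[-\phi_0,\phi_0]$. Then $G_\phi'=\sin(\phi-\theta)$ shows that $\omega=\theta$ almost everywhere, which gives sufficiency. ∎

**Lemma 3.** *Let $r>0$, let $0<u\le\tau/2$, and put $\phi=\arcsin u$. If $[s_0-r\phi,s_0+r\phi]\subset[0,\ell]$, then*
$$f_A(u)\ge-z_A(s_0)+r(X-1).$$
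*Equality forces $\theta(s_0+s)=s/r$ for $|s|\le r\phi$.*

*Proof.* The angle $\theta$ is the latitude of the unit tangent, so it is $(1/r)$-Lipschitz. Reversing $A$ does not change $f_A$, so we may assume $\theta(s_0)\ge0$. Put $\delta=\min(\theta(s_0),\phi)$.

Evaluate $G_\phi$ at $s_0+r(\phi-\delta)$ and $G_{-\phi}$ at $s_0-r\phi$. This gives
$$2\cos\phi\,\big(f_A(u)+z_A(s_0)\big)\ge\int_0^{r(\phi-\delta)}\!\sin\big(\phi-\theta(s_0+s)\big)\,ds+\int_0^{r\phi}\!\sin\big(\phi+\theta(s_0-s)\big)\,ds .$$
The arguments of the two sines are at least $\phi-\delta-s/r$ and $\phi+\delta-s/r$ respectively. Since $\phi\le\pi/6$, these lower bounds lie in $[0,\pi/3]$, while the arguments are at most $2\pi/3$. Each sine is therefore at least the sine of its lower bound. So the right side is at least
$$r\big(1-\cos(\phi-\delta)+\cos\delta-\cos(\phi+\delta)\big)=2r(1-\cos\phi)+r(1-\cos\delta)(2\cos\phi-1).$$
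Dividing by $2\cos\phi$ proves the inequality.

Equality forces $\delta=0$. Both arguments then lie in $[0,\pi/3]$, so they must equal their lower bounds. ∎

### 4.3 Proof of inequality (2)

Let $0<u<\tau$ and $v=\tau-u$. We show that
$$f_A(u)+f_B(v)\ge M(u). \tag{13}$$
For the chords given by Lemma 1, let $m_A$ and $m_B=m_A+d$ be the heights of the two midpoints. Evaluating the maxima at $s_\pm$ and $t_\pm$ gives
$$f_A(u)\ge pa-m_A,\qquad f_B(v)\ge qb+m_B. \tag{14}$$

First take $(a,b)=(p/c,\,q/c)$. This is allowed because $a\le u$ and $b\le v$, so $a^2+b^2<\tau^2$. Then $d\ge1/c$, and
$$f_A(u)+f_B(v)\ge\frac{p^2+q^2+1}{c}=c .$$
If $r=0$, then $M=c$ and (13) is proved.

Now let $r>0$. By symmetry assume $u\le\tau/2$. Then $X\le Y$, so $M=\max\{c,\;Y+r(X-1)\}$.

Apply Lemma 1 with $(a,b)=(0,v)$, and write $s_0=s_\pm$. The midpoint of $B(t_\pm)$ lies in the convex set $W_A$, at height $d\ge\sqrt{1-v^2}$ above $A(s_0)$. The distance from $A(s_0)$ to either endpoint plane of $A$ is therefore at least
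$$\tau\sqrt{1-v^2}\ge\sqrt{\tau^2-v^2}\ge\sqrt3\,u\ge r\arcsin u .$$
So Lemma 3 applies. Together with the second inequality in (14), it gives
$$f_A(u)+f_B(v)\ge r(X-1)+qv+\sqrt{1-v^2}=r(X-1)+Y .$$
This proves (13). Integrating over $u$ and applying Lemma 2 to both arcs gives (2). ∎

## 5. The extremal clasp

### 5.1 Construction

Let $v=\tau-u$. For $0<u\le\tau/2$,
$$c\ge Y+r(X-1)\iff r\le\frac{X+1}{c+Y}\iff(1-r^2)X+1+r^2-2rY\ge0. \tag{15}$$
The last expression is increasing in $u$. So there is $u_0\in[0,\tau/2]$ for which $M$ is given by the middle column below. Define $x(u)$ by the last column.

| interval | $M(u)$ | $x(u)$ |
|---|---|---|
| $I_1=(0,u_0)$ | $Y+r(X-1)$ | $ru$ |
| $I_2=(u_0,\tau-u_0)$ | $c$ | $p/c$ |
| $I_3=(\tau-u_0,\tau)$ | $X+r(Y-1)$ | $u$ |

Some of these intervals may be empty. In particular $u_0=0$ when $r=0$.

The ratio $x(u)/u$ is nondecreasing and takes values in $[r,1]$. Indeed, on $I_2$ it equals $X/c=(1+q^2/X^2)^{-1/2}$, which is increasing and at most $1$. For $u_0<u\le\tau/2$, (15) and $c\le XY$ give $r\le(X+1)/(c+Y)\le X/c$. Consequently,
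$$x(u)\text{ is strictly increasing, and }x(u)-ru\text{ is nondecreasing}. \tag{16}$$
Also $x(0+)=0$ and $x(\tau-)=\tau$.

Define $f(u)=f(0)+\int_0^ux\,dp$ on $[0,\tau)$. Since $u\,dp=dX$, we have $df=r\,dX$ on $I_1$ and $df=dX$ on $I_3$. On $I_2$ we have $d\big(f(u)+f(v)\big)=dc$. As $M$ is continuous, we can choose $f(0)$ so that
$$f(u)+f(\tau-u)=M(u)\qquad(0<u<\tau). \tag{17}$$

**Lemma 4.** *For all $u,v\in[0,\tau)$, not necessarily with sum $\tau$,*
$$D(u,v):=f(u)+f(v)-c(u,v)\ge0 .$$

*Proof.* For $u\in[0,u_0]$, the function $D$ is concave in $X$, since $f$ is affine in $X$ there and $c=\sqrt{X^2+q^2}$. By symmetry it suffices to treat $u,v\in\{0\}\cup[u_0,\tau)$.

We have $\partial D/\partial p=x(u)-p/c(u,v)$. This has the sign of $u+v-\tau$ for $u\in I_2$, and it is nonnegative for $u\in I_3$.

Suppose $u,v\ge u_0$ are both positive. Since $D$ is nondecreasing in $v$ on $I_3$, we may assume $v\le\tau-u_0$. Then $D(\cdot,v)$ attains its minimum over $[u_0,\tau)$ at $\tau-v$. There it equals $M-c\ge0$. If $u_0=0$, continuity finishes the proof.

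If $u_0>0$, it remains to treat $v=0$. The function $D(\cdot,0)$ is nonincreasing on $[0,\tau)$, because $x(u)\le u=p/c(u,0)$. It vanishes on $I_3$, by (17) and the formula $f=f(0)+r(X-1)$ on $I_1$. Hence it is nonnegative. ∎

Now define
$$g(x)=\sup_{0\le u<\tau}\big(p|x|-f(u)\big),$$
and let $\Gamma$ be the boundary of the convex region $\{z\ge g(x)\}$ in the $xz$-plane. Lemma 4 and Cauchy–Schwarz give
$$g(x)+g(y)\le\sup_{p,q\ge0}\Big(p|x|+q|y|-\sqrt{1+p^2+q^2}\Big)\le-\sqrt{1-x^2-y^2} \tag{18}$$
whenever $x^2+y^2\le1$. In particular $g(0)=-f(0)\le-\frac12$ and $g(\tau)\le f(0)-\sigma$.

As a function of $p$, the function $f$ is convex with derivative $x(u)$. By Legendre duality, $\Gamma$ has slope $\pm p$ at abscissa $\pm x(u)$. Jumps of $x(u)$ correspond to straight segments. Beyond the points $(\pm\tau,g(\tau))$, the curve continues along tangent rays of inclination $\pm\phi_0$.

On the right half of $\Gamma$ the inclination satisfies $\sin\theta=u$, so $d\theta/ds=du/dx$. By (16), $\Gamma$ is $C^1$. If $r>0$, it is $C^{1,1}$ with curvature at most $1/r$.

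Let $A_0=\Gamma\cap W_A$, let $B_0$ be its image under $(x,0,z)\mapsto(0,x,-z)$, and set $C_{\tau,r}=(A_0,B_0)$. We check that this is an admissible clasp attaining the bound.

*Constraints.* We have $f(0)\le f(\tau/2)=\frac12M(\tau/2)\le\frac2{\sqrt3}-\frac12<R$. Hence $\tau g(\tau)+\sigma\tau<R$, so the endpoints of $A_0$ lie on the straight rays. Also $-\tau g(0)<R$, so $A_0\subset W_B$. The same holds for $B_0$.

*Linking.* The horizontal projections cross once, transversally, with $B_0$ above $A_0$.

*Distance.* Consider a point of $A_0$ with horizontal coordinate $x$ and a point of $B_0$ with horizontal coordinate $y$. If $x^2+y^2\ge1$, they are at least $1$ apart. Otherwise their squared distance is $x^2+y^2+(g(x)+g(y))^2$, which is at least $1$ by (18).

*Length.* Legendre duality gives $f_{A_0}=f_{B_0}=f$, and both arcs satisfy the equality conditions of Lemma 2. By (17), equality holds in (2).

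### 5.2 Uniqueness

Suppose $(A,B)$ gives equality in (2). Then equality holds in Lemma 2 for both arcs, so both unfolded curves are convex with inclinations in $[-\phi_0,\phi_0]$. By continuity, equality also holds in (13) for every $u\in(0,\tau)$.

For $u$ in $I_1$, $I_2$ or $I_3$, the bound $M(u)$ came from Lemma 1 with $(a,b)$ equal to $(0,v)$, $(p/c,q/c)$ or $(u,0)$, respectively. Equality forces
$$|h|=a,\qquad|k|=b,\qquad d=\sqrt{1-a^2-b^2}. \tag{19}$$
For $u\in I_2\cup I_3$ we have $a=x(u)$, and equality also forces $s_\pm$ to maximize $\pm p\xi-z_A$.

*Both arcs lie in vertical planes.* If $\tau<1$, Lemma 2 shows that $\alpha$ and $\beta$ traverse segments parallel to the $x$- and $y$-axes monotonically. If $\tau=1$, then $|h|=a$ shows that $\alpha$ traverses a segment monotonically on $[s_-,s_+]$. As $u\to1$ we have $p\to\infty$, so $\xi(s_-)\to0$ and $\xi(s_+)\to\xi(\ell)$. Hence all of $\alpha$ is such a segment, and likewise $\beta$.

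The two segments meet, and they are not collinear, because the degree is nonzero. Translate their unique common point to the horizontal origin. This point is the common horizontal midpoint in every application of Lemma 1.

*Both arcs have the shape of $\Gamma$.* Use signed distance from the origin as abscissa in the plane of $A$. For $u\in I_2\cup I_3$, the supporting lines of $A$ with slopes $\pm p$ touch it at abscissas $\pm x(u)$. The same holds for $u\in I_1$, by the equality case of Lemma 3.

Thus the Legendre transforms of $A$ and $\Gamma$ have the same derivative at almost every slope in $(-\tan\phi_0,\tan\phi_0)$, so they differ by a constant. It follows that $A$ is a subarc of a vertical translate of $\Gamma$, containing the whole curved part. The same holds for $B$, upside down. Equality in (13), together with (17), shows that the two vertical translations agree. We may take them to be zero.

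*The planes are perpendicular.* Let $\vartheta$ be the angle between them. Since $g$ is even, the distance constraint gives
$$J(x,y):=x^2+y^2+(g(x)+g(y))^2-1\ge2|xy\cos\vartheta|\qquad(|x|,|y|<\tau).$$
By (19), $J(a,b)=0$ for one of the pairs above with $b>0$. If $a>0$, this forces $\cos\vartheta=0$. If $a=0$, then $g'(0)=0$ gives $J(x,b)=o(|x|)$, which again forces $\cos\vartheta=0$. This proves uniqueness.

### 5.3 The two special cases

For $r=0$ we have $u_0=0$ and
$$x(u)=\frac pc=\frac{u\sqrt{1-(\tau-u)^2}}{\sqrt{1-u^2(\tau-u)^2}} .$$
Also $g(x(u))+g(x(\tau-u))=-1/c$, which gives $g(0)+g(\tau)=-\sigma$ as $u\to0$. These are the parametrization and normalization of [1, Theorem 9.5]. This proves assertion 1.

For ordinary ropelength we use the following description from [2, §2]. A curve of positive reach is $C^{1,1}$. The reach of an embedded $C^{1,1}$ curve is the smaller of its infimal radius of curvature and half the least distance of a *critical pair*, meaning two distinct points each lying in the normal cone of the other.

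A clasp of reach at least $1/2$ is therefore $\frac12$-admissible. Conversely, $C_{\tau,1/2}$ has curvature at most $2$, and its components are at least $1$ apart. Each component is a convex arc of total turning $2\phi_0\le\pi$, symmetric about its axis. It contains a critical pair only when $\tau=1$, and such a pair joins its two vertical segments at distance $2$. Hence $C_{\tau,1/2}$ has reach at least $1/2$. This proves assertion 2 and completes the proof of Theorem C. ∎
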